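\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}

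\begin{document}

\title[Automata with Witt equivalent boundaries]{Quantum cellular automata with Witt equivalent boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A three-dimensional quantum cellular automaton leaves an invertible subalgebra on a boundary plane, and a topological commuting Hamiltonian in this subalgebra has an anyon theory. The Witt class of the anyon theory has been conjectured to determine the automaton up to circuits. We find exactly how much it determines. If two automata have periodic boundary Hamiltonians with Witt equivalent anyon theories, then they differ, up to circuits and ancillas, by a classical reversible cellular automaton. The difference is measured completely by the Brauer class of a central simple algebra over $\Q$, which may be any class split by $\R$. The automata need not be Clifford and the anyons need not be abelian. It follows that an automaton whose boundary carries such a Hamiltonian with abelian anyons has finite order.
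\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is concerned with the classification of quantum cellular automata in three dimensions, and with the question whether such an automaton is determined by the anyons on its boundary.

Let us first recall the situation in lower dimensions. A {\em quantum cellular automaton} (QCA) is an automorphism of the algebra of a spin system on $\Z^d$ which moves operators by a bounded distance. Modulo finite depth circuits and ancillas, these automorphisms form an abelian group $G_d$. It is known that $G_1=\Q_{>0}$ \cite{GNVW} and $G_2=0$ \cite{FH}. The second result comes from a reduction in dimension. A QCA on $\Z^{d+1}$ leaves on a hyperplane a tensor factor of a $d$-dimensional spin system, called an {\em invertible subalgebra}, and this subalgebra determines its class \cite{H3,JY}. An invertible subalgebra on a line can always be cut at a point, and an algebra which can be cut is trivial.

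\medskip

An invertible subalgebra on the plane cannot always be cut along a line. Haah, Fidkowski and Hastings \cite{HFH} found one which contains a commuting Hamiltonian with chiral anyons. This led to the conjecture that $G_3$ is classified by the {\em Witt class} \cite{DMNO} of the anyon theory on the boundary; see \cite{H2,S+}. For translation invariant Clifford automata modulo Clifford circuits, Haah obtained a classification by Witt groups of quadratic forms \cite{H2,H4}. Outside of the Clifford setting, progress has consisted of constructions and obstructions. All abelian Witt classes are now realized by invertible subalgebras \cite{S+,CSTWY}. Yang \cite{Y} and Kwan, Long and Haah \cite{KLH} proved that the chiral $\Z_p$ automata and the three-fermion automaton are not circuits. These results leave open the completeness part of the conjecture: must two automata with Witt equivalent anyons be equivalent?

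We answer this question for automata whose boundary algebras carry periodic topological Hamiltonians (Definition \ref{topological}). Our main result, Theorem \ref{main}, says that {\em two such automata with Witt equivalent anyon theories differ by a classical reversible cellular automaton}. They are equivalent if and only if a certain class in
\[
\Br^+(\Q):=\ker\big(\Br(\Q)\to\Br(\R)\big)
\]
vanishes, and every element of this group occurs. Thus the Witt class is not a complete invariant, and one further invariant makes it complete.

\medskip

Where does an algebra over $\Q$ come from? Suppose that the anyon theory is Witt trivial. By condensing a Lagrangian algebra along a line we obtain commuting projections which separate the two half-planes. We call them a {\em wall}. A wall is not yet a cut, because its ground space is a topological Markov chain, and not a tensor product. The rational $K_0$-group of this chain is a matrix algebra over $\Q$, with multiplication given by placing projections one above the other. The two sides of the wall factor this matrix algebra into two central simple algebras. If they split, then further projections on each side reduce the transfer matrix of the chain to rank one, and the wall becomes a cut. If they do not split, no cut exists.

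We do not prove that every invertible subalgebra carries a periodic topological Hamiltonian, so our result is not a computation of all of $G_3$. Nor do we treat the other parts of the conjecture, namely that the Witt class is independent of the Hamiltonian, and which Witt classes occur. Periodicity is required only of the algebra and its Hamiltonian, and only in one direction. Circuits and ancillas are arbitrary.

\medskip

In \S\ref{one} we collect what we need about Markov chains and their algebras. In \S\ref{general} we define the anyon theory of a Hamiltonian and state the main theorem. Walls are constructed in \S\ref{walls}. In \S\ref{brauer} we attach a Brauer class to a wall and prove that it is a complete obstruction. Finally, in \S\ref{classical} we realize each Brauer class by a classical automaton and finish the proof.

\section{1-dimensional story: Path algebras}\label{one}

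This section treats the algebras which will live along a wall. Most of it is standard. The exception is Proposition \ref{factor}, which describes their tensor factors.

Throughout the paper, algebras of operators are unital, and are unions of finite-dimensional $C^*$-algebras. Their homomorphisms preserve $*$. Tensor products are algebraic, and a product of subspaces means its linear span. We write $K(\cN)=K_0(\cN)\otimes\Q$, so that $K(\cN_1\otimes\cN_2)=K(\cN_1)\otimes K(\cN_2)$. A {\em spin system} on $\Z^d$ is a tensor product of matrix algebras, one for each site, of arbitrary finite sizes. For a spin system the normalized trace identifies $K$ with $\Q$. A map is {\em local} if it enlarges supports by a bounded distance.

\subsection{Path algebras}

\subsubsection{Definition}
Let $\Lambda$ be a finite set of {\em labels}, and let $E_{\lambda\mu}$, $\lambda,\mu\in\Lambda$, be finite-dimensional Hilbert spaces. Assume that the {\em transfer matrix} $T=(\dim E_{\lambda\mu})$ is primitive, and fix $k\geq1$ such that $T^k$ has positive entries. For $a<b$ put
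\[
E^{ab}_{\lambda\mu}=\bigoplus_{\lambda_{a+1},\dots,\lambda_{b-1}}
E_{\lambda\lambda_{a+1}}\otimes\dots\otimes E_{\lambda_{b-1}\mu},
\qquad
\cW[a,b]=\bigoplus_{\lambda,\mu}\End(E^{ab}_{\lambda\mu}),
\]
and put $\cW[a,a]=\C^\Lambda$. Tensoring with identity operators embeds $\cW[a,b]$ in the algebra of any larger interval. The union $\cW$ is the {\em path algebra}. It is simple with center $\C$, and by the Perron--Frobenius theorem it has a unique tracial state. The subalgebras $\cW[a,b]$ and $\cW[b,c]$ commute. We denote the translation by $\sigma$.

\begin{lem}\label{cut}
Let $z\in\cW[0,0]$ be the projection onto one label.

(i) For $a\leq0\leq b$ we have $z\cW[a,b]z=z\cW[a,0]\otimes z\cW[0,b]$.

(ii) There are $s_i\in\cW[-k,k]$ with $\sum_i s_izs_i^*=1$.

(iii) $\cW[a,b]$ is generated by the algebras of its subintervals of length at most $2k$.

(iv) If $T$ has rank one, then $\cW$ is isomorphic to a spin chain, by an isomorphism which is local in both directions and commutes with $\sigma$.
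\end{lem}

\begin{proof}
Part (i) follows from the definition. Part (ii) holds because $z$ is non-zero in every simple summand of $\cW[-k,k]$. If $[a,b]\supset[-k,k]$, then the formula $x=\sum s_i(zs_i^*xs_jz)s_j^*$ shows that $\cW[a,b]$ is generated by $\cW[a,0]$, $\cW[-k,k]$ and $\cW[0,b]$. This gives (iii) by induction.

In case (iv), $T$ is the product of a column and a row of positive integers, so we may write $E_{\lambda\mu}=E^+_\lambda\otimes E^-_\mu$. With $\cH=\bigoplus_\lambda E^-_\lambda\otimes E^+_\lambda$ we get $E^{ab}_{\lambda\mu}=E^+_\lambda\otimes\cH^{\otimes(b-a-1)}\otimes E^-_\mu$. Hence $\cW[a,b]$ lies between the algebras of the intervals $[a+1,b-1]$ and $[a,b]$ in the spin chain with sites $\cH$.
\end{proof}

\subsubsection{The ring $K(\cW)$}
The following description goes back to Krieger \cite{Kr}; for ring structures on such groups see Killough and Putnam \cite{KP}. For $j\geq|\Lambda|$ we have $\Q^\Lambda=V\oplus\ker T^j$, where $V$ is the image of $T^j$. Let $\epsilon$ be the corresponding projection onto $V$. The operator $T$ is invertible on $V$.

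A projection $e\in\cW[a,b]$ has a {\em rank matrix} $X(e)$, whose entries are its ranks on the spaces $E^{ab}_{\lambda\mu}$. Enlarging the interval by one step replaces $X(e)$ by $TX(e)$ or by $X(e)T$. Passing to the limit, we obtain an isomorphism
\begin{equation}\label{K}
K(\cW)\cong\End(V),\qquad [e]=T^a\,\epsilon X(e)\epsilon\,T^{-b}.
\end{equation}
If $f\in\cW[c,d]$ and $c\geq b$, then $X(ef)=X(e)T^{c-b}X(f)$. Therefore
\begin{equation}\label{product}
[1]=1,\qquad[\sigma e]=T[e]T^{-1},\qquad [ef]=[e][f]\quad\text{if } c-b\geq|\Lambda|.
\end{equation}
The isomorphism \eqref{K} and the product formula remain valid after tensoring $\cW$ with a spin system, if ranks are divided by the dimension of the spins involved.

\subsection{Chains of commuting projections}

The next statement is a form of the Bravyi--Vyalyi decomposition \cite{BV}.

\begin{prop}\label{BV}
Let $p_n$, $n\in\Z$, be commuting projections in the spin chain with sites $\cH$, where $p_n$ acts on the sites $n,n+1$ and is the translate of $p_0$. Assume that all finite products of the $p_n$ are non-zero, and let $\cP$ be their commutant. Then for some $d\geq1$ there is a path algebra $\cW$, with labels placed at the multiples of $d$, and a local surjective homomorphism $\pi:\cP\to\cW$ which commutes with translation by $d$ and satisfies $\pi(p_n)=1$.
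\end{prop}

\begin{proof}
The subalgebras of $\End\cH$ through which $p_{n-1}$ and $p_n$ act on the site $n$ commute. So $\cH=\bigoplus_\lambda\cH^-_\lambda\otimes\cH^+_\lambda$, with the first acting on the spaces $\cH^-_\lambda$ and the second on the spaces $\cH^+_\lambda$. Let $E_{\lambda\mu}$ be the range of $p_n$ in $\cH^+_\lambda\otimes\cH^-_\mu$. The range of $p_a\cdots p_{b-1}$ on the sites $a,\dots,b$ is then
\[
\bigoplus_{\lambda,\mu}\cH^-_\lambda\otimes E^{ab}_{\lambda\mu}\otimes\cH^+_\mu.
\]
An element of $\cP$ supported in $[a+1,b-1]$ acts on this space through $\bigoplus\End(E^{ab}_{\lambda\mu})$, compatibly with enlarging the interval. Conversely, any element of $\bigoplus\End(E^{ab}_{\lambda\mu})$, extended by zero, belongs to $\cP$.

The matrix $(\dim E_{\lambda\mu})$ is not nilpotent. Choose a strongly connected component of its graph which contains a cycle, let $d$ be its period, and let $\Lambda$ be one of its cyclic classes. A path which starts and ends in $\Lambda$ visits $\Lambda$ every $d$ steps. Hence, for $a,b\in d\Z$, the summands with $\lambda,\mu\in\Lambda$ form a path algebra with a primitive transfer matrix. We let $\pi$ be the action on these summands.
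\end{proof}

\subsection{Tensor factors of a path algebra}

Let $\wt\cW$ be the tensor product of $\cW$ with an arbitrary spin chain, whose spins are placed between consecutive labels. Parts (i)--(iii) of Lemma \ref{cut} hold for $\wt\cW$.

\begin{prop}\label{factor}
Suppose that $\wt\cW=\cW_1\otimes\cW_2$, and that for some $c$ every element of $\wt\cW[a,b]$ is a sum of products of elements of $\cW_1$ and $\cW_2$ lying in $\wt\cW[a-c,b+c]$. Then there are projections $e\in\cW_1$ and $f\in\cW_2$ such that $[ef]\in\End(V)$ has rank one.
\end{prop}

\begin{proof}
Take $n$ large. Let $C_i\subset\cW_i$ be the smallest subalgebras such that $C=C_1\otimes C_2$ contains $\wt\cW[-n,n]$. They are finite-dimensional, and they are generated by the tensor components of the generators given by Lemma \ref{cut}(iii). The components of a generator either lie in $\wt\cW[-n,n]$ or are supported near $\pm n$. So $C$ is generated by $\wt\cW[-n,n]$ and by some elements of $\wt\cW(-\infty,-k]$ and of $\wt\cW[k,\infty)$. We call the latter the outer generators.

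By Lemma \ref{cut}(ii), the corner $zCz$ is generated by the elements $zs^*xs'z$, where $x$ is a generator of $C$ and $s,s'\in\cW[-k,k]$. If $x$ is an outer generator, this element equals $(zx)(zs^*s'z)$. It now follows from Lemma \ref{cut}(i) that
\[
zCz=C_-\otimes C_+,\qquad C_-\subset z\wt\cW(-\infty,0],\quad C_+\subset z\wt\cW[0,\infty).
\]
Let $p_\pm\in C_\pm$ be minimal projections. The rank matrix of $p=p_-p_+$ is the product of a non-zero column and a non-zero row with non-negative entries. So $[p]$ has rank one. On the other hand, $p$ is minimal in $C$, and hence equivalent in $C$ to a projection $ef$ with $e\in C_1$, $f\in C_2$.
\end{proof}

\section{Generalities on invertible subalgebras and their anyons}\label{general}

We now pass to the plane. We recall the relation between automata and invertible subalgebras, say what we mean by an anyon theory, and state the main theorem.

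\subsection{Invertible subalgebras}

We use coordinates $(x,y)$ on $\Z^2$, and write $U^{+r}$ for the $r$-neighborhood of $U$ in the sup metric. For a subalgebra $A$ of a spin system $\cM$, we denote by $A'$ its commutant and by $A(U)$ the algebra of its elements supported in $U$.

\begin{dfn}[\cite{H3}]
The subalgebra $A$ is {\em invertible} if there is an $\ell$ such that $\cM(U)\subset A(U^{+\ell})A'(U^{+\ell})$ for all $U$. Two invertible subalgebras are {\em equivalent} if, after tensoring each with a spin system, they are related by an isomorphism which is local in both directions.
\end{dfn}

If $A$ is invertible, then $\cM=A\otimes A'$, and both factors are simple. The equivalence classes $[A]$ form a group under tensor product, with $[A']=-[A]$. If $\alpha$ is a QCA of spread $\ell$ on $\Z^3$, and $t$ denotes the third coordinate, then
\begin{equation}\label{boundary}
\alpha(\cM(t\leq0))=\cM(t\leq-\ell)\otimes A,
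\end{equation}
where $A$ is an invertible subalgebra of the slab $-\ell<t\leq\ell$. It is called the {\em boundary algebra}. The map $\alpha\mapsto[A]$ is an isomorphism from $G_3$ onto the group of classes of invertible subalgebras; see \cite[Theorem 3.15]{H3} and \cite{JY}. Its inverse sends $A$ to the automaton which shifts the copies of $A$ by one step in a stack of copies of $A\otimes A'$. We identify the two groups.

The following facts are well known (compare \cite{FHH,H3}).

\begin{lem}\label{basic}
Let $A$ be invertible.

(i) $A(U_1\cup\dots\cup U_n)\subset A(U_1^{+\ell})\cdots A(U_n^{+\ell})$.

(ii) If $A$ is supported in a left or right half-plane, then $[A]=0$.

(iii) The image $A^\rho$ of $A$ under the reflection $\rho(x,y)=(1-x,y)$ satisfies $[A^\rho]=-[A]$.
\end{lem}

\begin{proof}
(i) Write the given element as a sum of products of elements of the $\cM(U_i)$, decompose each of them in $A\otimes A'$, and apply the trace to the factor $A'$.

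(ii) This is the Eilenberg swindle. We may assume that $\cM$ is supported in a left half-plane. Let $A_n\otimes A_n'$ be a copy of $\cM$ moved $n$ steps to the left. Then
\[
\bigotimes_{n\geq0}(A_n\otimes A_n')=A_0\otimes\bigotimes_{n\geq0}(A_{n+1}\otimes A_n').
\]
The left side is a spin system, and the last product is locally isomorphic to it.

(iii) Suppose that two invertible subalgebras $B,C$, their commutants and their spin systems agree on a right half-plane. We claim that $[B]=[C]$. Far to the right, the algebra of a site $v$ lies in $B(v^{+\ell})\otimes C'(v^{+\ell})$. This embeds the spin system $\cM_+$ of a half-plane locally in $B\otimes C'$. An element of $B\otimes C'$ commutes with all sites of $\cM_+$ which are not near its support. Hence $B\otimes C'$ factors locally as $\cM_+\otimes E$, with $E$ invertible. Elements supported far to the right lie in $\cM_+$, so by (i) the algebra $E$ is supported in a left half-plane. The claim follows from (ii).

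Now fold the plane by identifying $v$ with $\rho v$. This turns $A$ into an invertible subalgebra of the half-plane $x\geq1$, which agrees with $A\otimes A^\rho$ far to the right. So $[A\otimes A^\rho]=0$.
\end{proof}

\subsection{Topological Hamiltonians}

\subsubsection{Local algebras}
By a {\em Hamiltonian} in $A$ we mean a family of commuting projections $h_v\in A(v^{+r})$, $v\in\Z^2$. For finite $U$ put $P_U=\prod_{v\in U}h_v$. We call any structure on the plane {\em periodic} if it is invariant under some non-zero vertical translation. For a Hamiltonian this includes the periodicity of $\cM$ and $A$.

Following \cite[Appendix E]{Kit} and \cite{H1}, we describe anyons through the operators in a region which commute with the Hamiltonian around it. Fix $s\geq2r$. For a rectangle $R$, define the finite-dimensional algebra
\[
\cO(R)=\{\,aP_{R^{+s}\setminus R}\ :\ a\in A(R^{+r}),\ [a,h_v]=0\text{ for all }v\notin R\,\},
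\]
and put $\cO(\emptyset)=\C$. For $U\subset R$ there is a homomorphism
\begin{equation}\label{inclusion}
\cO(U)\to P_{R\setminus U}\,\cO(R)\,P_{R\setminus U},\qquad a\mapsto aP_{R^{+s}\setminus U}.
\end{equation}
Consider the following conditions, for some choice of $r$ and $s$.

\smallskip
(T1) The map \eqref{inclusion} is bijective for all rectangles $U\subset R$, including $U=\emptyset$.

(T2) If $U$ contains a translate of $[0,r]^2$, then the image of \eqref{inclusion} generates $\cO(R)$ as a two-sided ideal.
\smallskip

The first is a condition of local topological order, in the spirit of \cite{JNPW}. The second says that the excitations in $R$ can be gathered in $U$ by operators near $R$. In the toric code, for example, (T1) says that a string with ends in $U$ can be deformed into a neighborhood of $U$, and (T2) says that the ends of any string can be moved into $U$. By (T1), the algebras $\cO(R)$ do not change if we replace $(r,s)$ by $(r',s')$ with $r'\geq r$ and $s'\geq 2r'+s$.

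\subsubsection{The anyon theory}
Assume (T1) and (T2). An {\em excitation located in $R$} is a projection $e\in\cO(R)\otimes\Mat_n$. By \eqref{inclusion} it is also located in every larger rectangle. A morphism $e\to f$ is a matrix $a$ over $\cO(R)$ with $a=fae$, where $R$ is any rectangle in which both are located. We obtain a semisimple $C^*$-category with finitely many simple objects. By (T2), every object is isomorphic to one located in any given translate of $[0,r]^2$.

If $R_1,\dots,R_n\subset R$ are more than $4s$ apart from each other, then multiplication, followed by multiplication by $P_{R^{+s}\setminus\bigcup R_i}$, maps $\bigotimes\cO(R_i)$ to $\cO(R)$. This defines the {\em juxtaposition} $e_1\boxtimes\dots\boxtimes e_n$ of excitations, and of morphisms, located in the $R_i$. As in \cite{DHR}, one forms tensor products by moving objects apart and juxtaposing them, and braidings by exchanging their positions.

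\begin{dfn}\label{topological}
Let $\cC$ be a unitary modular tensor category. A Hamiltonian is {\em topological with anyon theory $\cC$} if it satisfies (T1) and (T2), and its category of excitations is unitarily equivalent to $\cC$ as a braided category. That is, juxtaposition corresponds to the tensor product of objects of $\cC$ placed at the given positions in the plane, compatibly with enlarging the rectangles and with iterating the juxtaposition.
\end{dfn}

Thus an identity between string diagrams in $\cC$ gives an identity in $\cO(R)$, for any rectangle $R$ containing the objects involved.

For the Hamiltonian $h_v\otimes h'_v$ in a tensor product $A\otimes B$, the algebras $\cO(R)$ are the tensor products of those of the factors. So the anyon theory is the Deligne product of the two theories. The reflection $\rho$ reverses the braiding.

\subsection{Statement of the main theorem}

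Two modular categories $\cC,\cD$ are {\em Witt equivalent} if the Deligne product of $\cC$ with the reverse of $\cD$ is a Drinfeld center \cite{DMNO}. A {\em classical automaton} is a reversible cellular automaton on $S^{\Z^3}$, where $S$ is a finite set. It acts by conjugation on the spin system with sites $\C^S$, and so defines a QCA. Let $G_3^{\rm cl}\subset G_3$ be the subgroup of classes of classical automata.

\begin{thm}\label{main}
(i) Let $A$ and $B$ be invertible subalgebras carrying periodic topological Hamiltonians with Witt equivalent anyon theories. Then $[A]-[B]\in G_3^{\rm cl}$.

(ii) Every class in $G_3^{\rm cl}$ contains an invertible subalgebra carrying a periodic topological Hamiltonian with trivial anyon theory. Hence the classes in $G_3$ which realize a given Witt class, if there are any, form exactly one coset of $G_3^{\rm cl}$.

(iii) There is an isomorphism $\delta:G_3^{\rm cl}\to\Br^+(\Q)$.
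\end{thm}

\begin{cor}
Suppose that the boundary algebra of a QCA on $\Z^3$ carries a periodic topological Hamiltonian whose anyon theory has finite order in the Witt group, for example an abelian theory. Then the QCA has finite order in $G_3$.
\end{cor}

\begin{proof}
Apply (i) to $A^{\otimes n}$ and $\C$, and use that $\Br(\Q)$ is a torsion group. Abelian theories have finite Witt order by \cite[\S5.3]{DMNO}.
\end{proof}

The proof of the theorem is completed in \S\ref{end}.

\section{2-dimensional story: Walls}\label{walls}

Lagrangian algebras are known to describe gapped boundaries of anyon theories \cite{KK,FSV}. In this section we carry out the corresponding condensation inside a given invertible subalgebra, by exactly commuting local projections.

\subsection{Definition of a wall}

\begin{dfn}\label{wall}
A {\em wall} in a periodic invertible subalgebra $A$ consists of the following periodic data. The first is a family of commuting projections in $A$, finite up to translation, all of whose finite products are non-zero. The second is a pair of subalgebras $\cL,\cR\subset A$, which commute with each other and with these projections. We require:

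(W1) for some $c$, $A(x\leq-c)\subset\cL\subset A(x\leq c)$ and $A(x\geq c)\subset\cR\subset A(x\geq-c)$;

(W2) for every $a\in A$ there is a finite product $P$ of the projections such that $PaP\in\cL\cR P$.
\end{dfn}

If (W2) holds for $P$, it holds for any product with more factors. Walls pass to tensor products and to reflections. So by Lemma \ref{basic}(iii), the classes of algebras with a wall form a subgroup $G_3^{\rm w}\subset G_3$.

\begin{thm}\label{condensation}
Let $A$ carry a periodic topological Hamiltonian whose anyon theory $\cC$ is a Drinfeld center. Then the tensor product of $A$ with a suitable spin system has a wall.
\end{thm}

\subsection{Lagrangian algebras}

A Drinfeld center contains a {\em Lagrangian algebra} $\Gamma$. This is a connected commutative separable algebra, all of whose local modules are direct sums of copies of $\Gamma$ \cite[\S4]{DMNO}. By \cite{CGGH} we may take $\Gamma$ to be a Q-system: its multiplication $m$ satisfies $mm^*=1$, and $m,m^*$ satisfy the Frobenius relations. A given object carries only finitely many connected Q-system structures up to unitary isomorphism \cite{IK}.

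Place copies of $\Gamma$ at several points of the plane. By the Frobenius relations and commutativity, the projections $m^*m$ attached to neighboring pairs of copies commute with each other. Their product over a connected graph is $\Delta\Delta^*$, where $\Delta$ is the isometry from $\Gamma$ to the product of all the copies given by iterating $m^*$. Under $\Delta$, multiplying a further copy into $\Gamma$ corresponds to multiplying it into any one of the copies.

For objects $Y,Z$, let $Y\boxtimes\Gamma\boxtimes Z$ denote the product with $Y$ on the left and $Z$ on the right. It is a $\Gamma$-bimodule, the two actions being multiplication into the middle factor from above and from below. Given $\gamma:1\to Y\boxtimes\Gamma$, let $c_-(\gamma):\Gamma\to Y\boxtimes\Gamma$ be the morphism which applies $\gamma$ on the left and multiplies the new copy of $\Gamma$ into the old one. Define $c_+(\gamma'):\Gamma\to\Gamma\boxtimes Z$ in the same way on the right. The following lemma is a standard consequence of the theory of $\alpha$-induction \cite{BEK}.

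\begin{lem}\label{opaque}
Every bimodule map $\phi:\Gamma\to Y\boxtimes\Gamma\boxtimes Z$ is a finite sum of composites $c_-(\gamma)c_+(\gamma')$.
\end{lem}

\begin{proof}
The target is $(Y\boxtimes\Gamma)\otimes_\Gamma(\Gamma\boxtimes Z)$, and the bimodule dual to $Y\boxtimes\Gamma$ is $Y^*\boxtimes\Gamma$. So $\phi$ corresponds to a bimodule map $\psi:Y^*\boxtimes\Gamma\to\Gamma\boxtimes Z$. On the source of $\psi$, the two actions agree when the acting copy of $\Gamma$ is carried from top to bottom around the right side. On the target they agree when it is carried around the left side. The image of $\psi$ has both properties. It is therefore a local module, and hence a sum of copies of $\Gamma$.

Thus $\psi$ is a sum of maps factoring through $\Gamma$. Equivalently, $\phi$ is a sum of tensor products over $\Gamma$ of bimodule maps $\Gamma\to Y\boxtimes\Gamma$ and $\Gamma\to\Gamma\boxtimes Z$. These maps are equal to $c_-(\gamma)$ and $c_+(\gamma')$, where $\gamma,\gamma'$ are their composites with the unit of $\Gamma$.
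\end{proof}

\subsection{Proof of Theorem \ref{condensation}}

\subsubsection{The projections}
Vertical translation by a period acts on $\cC$ by a unitary braided autoequivalence. By the finiteness statement above, some power of it preserves $\Gamma$. So we can choose $M$, much larger than $\ell,r,s$, such that the translation $\sigma$ by $(0,M)$ preserves the Hamiltonian and there is a unitary isomorphism of algebras $\theta:\Gamma\to\sigma\Gamma$.

We call the squares
\[
B_{ij}=(iM,jM)+[0,r]^2,\qquad |i|\leq10,\quad j\in\Z,
\]
the {\em holes}. Choose excitations $e_{i0}\in\cO(B_{i0})\otimes\Mat_N$ and unitary isomorphisms $u_{i0}:\Gamma\to e_{i0}$. Extend them to all $j$ by $e_{i,j+1}=\sigma e_{ij}$ and $u_{i,j+1}=\sigma(u_{ij})\theta$. We tensor $A$ with one copy of $\Mat_N$ at each hole, and keep the notation $A$ for the result. Then $e_{ij}\in A$.

For a pair $\kappa$ of horizontally or vertically adjacent holes, let $S_\kappa$ be the smallest rectangle containing both. Through the $u_{ij}$, the morphism $m^*m$ becomes a projection $q_\kappa\in A$ located in $S_\kappa$. It commutes with all $h_v$ for $v$ outside of the holes. The projections of our wall are:

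\smallskip
(a) the $h_v$, for $v$ in the band $|x|\leq17M$ and outside of the holes;

(b) the products $p_\kappa=q_\kappa\prod h_v$, over all $v\in S_\kappa^{+2M}$ outside of the holes.
\smallskip

This family is periodic, and its members have supports of diameter less than $6M$. If $\kappa,\kappa'$ have no common hole, then $q_\kappa,q_{\kappa'}$ have disjoint supports. If they have one, let $R$ be the smallest rectangle containing $S_\kappa\cup S_{\kappa'}$. Both $p_\kappa$ and $p_{\kappa'}$ contain the factors $h_v$ for all $v\in R^{+s}$ outside of the holes. So their commutator can be computed in $\cC$, where it vanishes. (If $R$ contains a fourth hole, both morphisms act on its contents as the identity.) Finally, any finite product of the projections dominates a projection representing $\Gamma$ in a large rectangle, and so is non-zero.

Let $\cL$ and $\cR$ be the commutants of this family in $A(x<0)$ and in $A(x>0)$. Condition (W1) is clear, and it remains to prove (W2).

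\subsubsection{Reduction to a morphism of excitations}
Let $a\in A$ be supported in $|y|\leq(n-3)M$. By Lemma \ref{basic}(i), $a$ is a sum of products $a_-a_+a_0$, whose factors are supported within distance $\ell$ of the parts $x<-14M$, $x>14M$ and $|x|\leq14M$ of the support of $a$. It suffices to treat one such product. Put
\begin{gather*}
R=[-16M,16M]\times[-nM,nM+r],\\
U_\pm=\big(\pm[13M,15M]\big)\times[-(n-1)M,(n-1)M].
\end{gather*}
Let $q=\Delta\Delta^*$ be the projection attached to the holes with $|j|\leq n$, located in the smallest rectangle containing them. Let $P_0$ be the product of $q$ and of the $h_v$ for all $v\in R^{+s}$ outside of the holes. Let $Q_0$ be the same product without the factors $h_v$, $v\in U_-\cup U_+$. As excitations,
\[
P_0\cong\Gamma,\qquad Q_0\cong Y\boxtimes\Gamma\boxtimes Z,
\]
where $Y$ and $Z$ are the units of $\cO(U_-)$ and $\cO(U_+)$.

Let $P\leq P_0$ be a finite product of wall projections. Each factor of $Q_0$ commutes either with $a_-a_+$ or with $a_0$, by disjointness of supports. Hence
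\begin{equation}\label{insert}
Pa_-a_+a_0P=Pa_-a_+\,\phi\,P,\qquad\phi:=Q_0a_0P_0.
\end{equation}
Since $a_0$ is supported well inside $R$, the operator $\phi$ is a morphism $\Gamma\to Y\boxtimes\Gamma\boxtimes Z$.

We claim that $\phi$ is a bimodule map. Place a further copy $e$ of $\Gamma$ at distance about $M/2$ above $B_{0n}$, and work in a rectangle which contains it and $R$. Let $\mu$ be the morphism which multiplies $e$ into $e_{0n}$. It is given by an operator supported away from $a_0$. By the Frobenius relations,
\[
\mu(e\boxtimes P_0)=P_0\,\mu(e\boxtimes P_0),\qquad Q_0\,\mu=Q_0\,\mu(e\boxtimes Q_0).
\]
It follows that
\[
\phi\,\mu(e\boxtimes P_0)=Q_0a_0\mu(e\boxtimes P_0)=Q_0\,\mu\,a_0(e\boxtimes P_0)=Q_0\,\mu(e\boxtimes\phi).
\]
So $\phi$ commutes with the action from above. The same argument applies to the action from below.

\subsubsection{Separation of the two sides}
By Lemma \ref{opaque}, $\phi$ is a sum of composites $c_-(\gamma)c_+(\gamma')$. We can implement $c_-(\gamma)$ by creating $Y$ in $U_-$ and multiplying the new copy of $\Gamma$ into a hole of the leftmost column. This morphism is located in the rectangle
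\[
[-15M,-10M+r]\times[-(n-1)M,(n-1)M+r].
\]
So it is given by an operator $c_-\in A(x\leq-9M)$. Likewise $c_+(\gamma')$ is given by an operator $c_+\in A(x\geq9M)$. Thus $\phi=\sum c_-c_+P_0$, and \eqref{insert} becomes
\[
Pa_-a_+a_0P=\sum Pb_-b_+P,\qquad b_\pm=a_\pm c_\pm.
\]
Let $P_\pm$ be the product of the wall projections whose supports meet the support of $b_\pm$. These supports have diameter less than $6M$, so $P_-b_-P_-\in\cL$ and $P_+b_+P_+\in\cR$. If we include all factors of $P_\pm$ in $P$, then
\[
Pb_-b_+P=(P_-b_-P_-)(P_+b_+P_+)P.
\]
This proves (W2), and with it Theorem \ref{condensation}. \qed

\section{The Brauer class of a wall}\label{brauer}

In this section we decide when a wall can be improved to a cut. The result is the following.

\begin{thm}\label{injective}
There is an injective homomorphism $\delta:G_3^{\rm w}\to\Br^+(\Q)$.
\end{thm}

\subsection{From walls to splittings}

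Let $\cN=\cW\otimes\cM_0$, where $\cW$ is a path algebra with labels placed periodically on the line $x=0$, and $\cM_0$ is a periodic spin system on the plane. For a rectangle $U$, we let $\cN(U)$ be generated by the spins in $U$ and by the algebra of the interval of labels in $U$.

\begin{dfn}
A {\em splitting} of a periodic invertible subalgebra $A$ is a periodic factorization
\[
\cN=\cN_-\otimes\cN_+\otimes\iota(A')
\]
of such an algebra $\cN$, where $\iota:A'\to\cN$ is a local embedding, such that for some $c$:

(S1) $\cN_-$ is supported in $x\leq c$, and $\cN_+$ is supported in $x\geq-c$;

(S2) for every rectangle $U$, each element of $\cN(U)$ is a sum of products $n_-n_+\iota(a)$ with $n_\pm\in\cN_\pm$ and $a\in A'$ supported in $U^{+c}$.
\end{dfn}

It suffices to check (S2) for single spins far from the line. Indeed, by Lemma \ref{cut}(iii) only finitely many other generators remain, up to translation, and each has a finite decomposition.

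It also suffices to know that the three subalgebras commute and generate $\cN$. To see this, let $J$ be a non-zero ideal in one of them. Since $\cN$ is simple, we have $1=\sum j_in_i$ with $j_i\in J$ and $n_i\in\cN$. There is a projection $z\in J$ with $zj_i=j_i$ for all $i$, and then $z=1$. So the three algebras are simple with center $\C$. Their tensor product is then simple, and maps isomorphically onto $\cN$.

\begin{lem}\label{wall to splitting}
A wall in $A$ gives a splitting of $A$, in which $\cN_-$ and $\cN_+$ are quotients of $\cL$ and $\cR$.
\end{lem}

\begin{proof}
Choose a vertical strip containing the supports of the projections. Group its sites into tall blocks, and multiply together the projections whose supports begin in the same block. Now Proposition \ref{BV} applies. Let $\cP$ be the commutant of the grouped projections in $\cM$, and let $\cM_0$ be the spin system outside of the strip. We obtain a local surjection $\pi:\cP\to\cN=\cW\otimes\cM_0$.

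The algebra $\cP$ contains $\cL$, $\cR$ and $A'$. Let $b=\sum a_ia_i'\in\cP$, with $a_i\in A$ and $a_i'\in A'$. For a long enough product $P$ of the grouped projections, (W2) gives
\[
\pi(b)=\pi\Big(\sum Pa_iP\,a_i'\Big)\in\pi(\cL)\pi(\cR)\pi(A').
\]
We take $\cN_-=\pi(\cL)$, $\cN_+=\pi(\cR)$ and $\iota=\pi|_{A'}$. Condition (S1), and condition (S2) for distant spins, follow from (W1) and the invertibility of $A$.
\end{proof}

\subsection{The central simple algebra of a splitting}

Since $K(A)\otimes K(A')=K(\cM)=\Q$, we have $K(A')=\Q$. Put $D_\pm=K(\cN_\pm)$. By \eqref{K},
\begin{equation}\label{DD}
D_-\otimes D_+=K(\cN)=\End(V)
\end{equation}
as vector spaces. We regard $D_-$ and $D_+$ as subspaces of $\End(V)$.

\begin{prop}\label{csa}
The subspaces $D_\pm$ are commuting central simple subalgebras of $\End(V)$, and \eqref{DD} is an isomorphism of algebras. Both algebras split over $\R$.
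\end{prop}

\begin{proof}
The space $D_\pm$ is finite-dimensional and invariant under translation. So it is spanned by the classes of finitely many projections in $\cN_\pm$, and these may be moved arbitrarily far up or down. By \eqref{product}, the product of two such classes is the class of the product of the projections, provided that the first lies far below the second. Hence $D_\pm$ are subalgebras.

For $e\in\cN_-$ and $f\in\cN_+$ we have $[ef]=[e]\otimes[f]$, wherever $e$ and $f$ are placed. Using both orders, we find that $uv=u\otimes v=vu$ for $u\in D_-$ and $v\in D_+$. So \eqref{DD} is an isomorphism of algebras, and its factors are central simple.

Conjugation by $T$ preserves $D_\pm$. By the Skolem--Noether theorem, $T|_V$ is therefore a pure tensor in $D_-\otimes D_+$. By the Perron--Frobenius theorem, its normalized powers converge in $\End(V)\otimes\R$ to an operator of rank one. This limit is again a pure tensor $u\otimes v$. The rank of $u\otimes v$ is the product of the reduced ranks of $u$ and $v$, so both are equal to one. A central simple algebra with an element of reduced rank one is split.
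\end{proof}

The multiplication in $D_-$ is given by placing projections one above the other. So it does not change when the period is enlarged, or when a spin system is added to $\cN_-$. For a tensor product of splittings, $D_-$ is the tensor product of the corresponding algebras.

\subsection{The Brauer class is the only obstruction}

\begin{prop}\label{complete}
If $A$ has a splitting for which $D_-$ is split over $\Q$, then $[A]=0$.
\end{prop}

\begin{proof}
By \eqref{DD}, $D_+$ is split as well. Since $\cN$ has a unique tracial state $\tau$, so do its tensor factors $\cN_\pm$.

Every class $u\in K_0(\cN_\pm)$ with $\tau(u)>0$ is the class of a projection in a matrix algebra over $\cN_\pm$. Otherwise each large finite-dimensional subalgebra would have a tracial state which is negative on $u$, and a limit point of these would be a tracial state different from $\tau$.

The elements of reduced rank one span $D_\pm$, and $\tau(1)=1$. So one of them has non-zero trace, and a rational multiple of it is the class of a projection. We add a periodic column of matrix algebras to each of $\cN_\pm$. Then there are projections $e\in\cN_-$ and $f\in\cN_+$ such that $[ef]=[e]\otimes[f]$ has rank one.

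We absorb finitely many columns of spins into the spaces $E_{\lambda\mu}$, so that $e,f\in\cW$. This only multiplies $T$ by an integer. Enlarging the interval of $ef$ by $j$ steps at both ends replaces its rank matrix $X$ by $T^jXT^j$. For large $j$ this equals $T^j\epsilon X\epsilon T^j$, and has positive entries. So we may assume that $e,f\in\cW[1,n-1]$, and that the rank matrix of $ef$ in $\cW[0,n]$ is positive and of rank one.

Put $e_i=\sigma^{in}e$ and $f_i=\sigma^{in}f$, and let $\cP_1$ be the commutant of the projections $e_if_i$ in $\cN$. Let $\cW_1$ be the path algebra of the spaces $efE^{0n}_{\lambda\mu}$. Restriction to the ranges of the projections is a local homomorphism
\[
\pi_1:\cP_1\to\cN_1=\cW_1\otimes\cM_0.
\]
It is surjective, as one sees by extending operators by zero. By Lemma \ref{cut}(iv), $\cN_1$ is a spin system.

Let $\cN_{1,-}$ be the image of the commutant of the $e_i$ in $\cN_-$, and define $\cN_{1,+}$ similarly. Take $b=\sum n_-n_+\iota(a)\in\cP_1$, and let $E=\prod e_i$ and $F=\prod f_i$ over a large range of $i$. Then
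\[
\pi_1(b)=\pi_1(EFbEF)=\sum\pi_1(En_-E)\,\pi_1(Fn_+F)\,\pi_1\iota(a).
\]
So $\cN_1=\cN_{1,-}\otimes\cN_{1,+}\otimes\pi_1\iota(A')$ is again a splitting.

Since $\cN_1$ is a spin system, (S2) says that the three factors are invertible subalgebras, and that the last is locally isomorphic to $A'$. The first two are supported in half-planes. By Lemma \ref{basic}(ii), $[A']=0$.
\end{proof}

\subsection{The Brauer class is an obstruction}

\begin{prop}\label{obstruction}
If $[A]=0$, then $D_-$ is split over $\Q$ for every splitting of $A$.
\end{prop}

\begin{proof}
We have $A'\otimes\cM_1\cong\cM_2$ for some spin systems $\cM_1,\cM_2$. Neither they nor the isomorphism need be periodic. Let $S_-,S_+\subset\iota(A')\otimes\cM_1$ be the images of $\cM_2(x<0)$ and $\cM_2(x\geq0)$. Then
\[
\cN\otimes\cM_1=(\cN_-\otimes S_-)\otimes(\cN_+\otimes S_+).
\]
This factorization is local by (S2), and its factors are supported in $x\leq c$ and in $x\geq-c$ for some $c$.

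The spins with $x<-c$ commute with the second factor, and so belong to the first. Likewise the spins with $x>c$ belong to the second. Splitting them off, we obtain a factorization $\wt\cW=\cW_1\otimes\cW_2$, where $\wt\cW$ is the product of $\cW$ and of the spins with $|x|\leq c$. It is still local, as we see by taking partial traces over the outer spins. Moreover, $K(\cW_1)=D_-$ and $K(\cW_2)=D_+$ inside $\End(V)$.

By Proposition \ref{factor}, $D_-\otimes D_+$ contains a pure tensor of rank one. Hence $D_-$ has an element of reduced rank one, and is split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{injective}]
For $A$ with a wall, let $\delta[A]$ be the Brauer class of the algebra $D_-$ of a splitting. It lies in $\Br^+(\Q)$ by Proposition \ref{csa}. Fix $B$ with a wall, and a splitting of $B^\rho$. For any $A$ with a wall and with $[A]=[B]$, Proposition \ref{obstruction} applied to $A\otimes B^\rho$ shows that $D_-(A)$ is inverse to $D_-(B^\rho)$ in $\Br(\Q)$. So $\delta[A]$ depends only on $[A]$. The map $\delta$ is additive, and it is injective by Proposition \ref{complete}.
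\end{proof}

\section{Brauer classes of classical automata}\label{classical}

It remains to compare $G_3^{\rm w}$ with $G_3^{\rm cl}$. We first show that classical automata have trivial anyon theory. Then we construct one with any prescribed Brauer class.

\subsection{Direct factors of full shifts}

For a subshift of finite type $X$ on $\Z^2$, let $\cA(X)$ be its algebra of local moves. It is spanned by the partial bijections of $X$ which replace one finite pattern by another, where the two patterns are interchangeable in every configuration. For a full shift this is a spin system. We have $\cA(X\times X')=\cA(X)\otimes\cA(X')$, and a conjugacy induces a local isomorphism.

Suppose that $X\times X'$ is conjugate to a full shift. Then $X$ and $X'$ have fixed points. So they are retracts of the full shift, and hence of finite type. It follows that $\cA(X)$ is an invertible subalgebra. The next lemma is the classical form of \eqref{boundary}, and follows an idea of Kari \cite{Kar}.

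\begin{lem}\label{direct}
The group $G_3^{\rm cl}$ consists of the classes $[\cA(X)]$, where $X$ is a direct factor of a full shift on $\Z^2$.
\end{lem}

\begin{proof}
The automaton on $(X\times X')^\Z$ which shifts the components in $X$ is classical, and has class $[\cA(X)]$.

Conversely, let $\alpha$ be classical, of spread $\ell$ as a QCA. After a permutation of the alphabet, it fixes a constant configuration $0$. Write a configuration as $\alpha(\xi,\eta)$, where $\xi$ and $\eta$ are configurations on $t\leq0$ and on $t>0$. Since $\cM(t\leq-\ell)\subset\alpha(\cM(t\leq0))$, the symbols at $t\leq-\ell$ can be read and changed by local operations on $\xi$ alone. Let $X$ be the set of $\xi$ for which these symbols are $0$. Such $\xi$ vanish outside of a slab, so $X$ is a subshift on $\Z^2$.

Recording the symbols at $t\leq-\ell$, and then setting them to $0$, identifies the set of all $\xi$ locally with $S^{\{t\leq-\ell\}}\times X$. In the same way the set of all $\eta$ is $S^{\{t>\ell\}}\times X'$. So $X\times X'$ is conjugate to the full shift of the slab $-\ell<t\leq\ell$, and the boundary algebra in \eqref{boundary} is $\cA(X)$.
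\end{proof}

\begin{lem}\label{no anyons}
Such an algebra $\cA(X)$ carries a periodic topological Hamiltonian with trivial anyon theory.
\end{lem}

\begin{proof}
Let $0$ be a constant configuration in $X$, and let $h_v$ be the indicator function of the symbol $0$ at $v$. Let $X(R)$ be the finite set of configurations in $X$ which vanish outside of $R$. Since $X$ is of finite type, a pattern on $R$ surrounded by a wide frame of zeros comes from $X(R)$, and may be replaced by any other element of $X(R)$. So for $r$ large and $s$ much larger than $r$, we have $\cO(R)=\End(\C^{X(R)})$. The maps \eqref{inclusion} are induced by the inclusions $X(U)\subset X(R)$. Hence (T1) and (T2) hold, and the category of excitations is the category of finite-dimensional Hilbert spaces with its usual tensor product.
\end{proof}

\subsection{A subshift attached to a central simple algebra}

We use the state sum of a separable algebra \cite{FHK}, with an element inserted at the corners to make all weights positive. Changes of basis will be realized by state splitting \cite{W}, as in the work of Kim and Roush on positive matrices \cite{KR}.

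\subsubsection{Positive weights}
Let $W(i,j,k,l)$ be positive integers, with indices in a finite set. They define a subshift of finite type $X(W)$. A configuration assigns an index to each edge of the square lattice. It also makes one of $W(i,j,k,l)$ choices at each vertex whose east, north, west and south edges have the indices $i,j,k,l$.

Let $D$ be a central simple algebra over $\Q$ which splits over $\R$, with reduced trace $\tr$. For $g\in D$ and a basis $\beta=(\beta_i)$ with dual basis $(\beta^i)$, put
\[
\Phi(a,b,c,d)=\tr(agbgcgdg),\qquad W^\beta(i,j,k,l)=\Phi(\beta_i,\beta_j,\beta^k,\beta^l).
\]
Fix an idempotent $g_0\in D\otimes\R$ of rank one. Call $\beta$ {\em positive} if all $\tr(g_0\beta_i)$ and $\tr(g_0\beta^i)$ are positive. Since $\tr(g_0^2)=1$, any basis which spans a sufficiently narrow cone with $g_0$ in its interior is positive. For $g=g_0$ we have
\[
\Phi(a,b,c,d)=\tr(ag_0)\tr(bg_0)\tr(cg_0)\tr(dg_0).
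\]
So for a positive basis, the weights $W^\beta$ are positive when $g$ is close to $g_0$.

\begin{prop}\label{construction}
There are a basis $\beta$ of $D$, consisting of invertible elements, and an invertible $g\in D$ with $\tr(g^4)\neq0$, such that the weights $W^\beta$ are positive integers and $X(W^\beta)$ is a direct factor of a full shift.
\end{prop}

\begin{proof}
Choose a positive basis $\beta$ of invertible elements. We use the same $g_0,g,\beta$ for $D^{\rm op}$. Consider the algebra $D\otimes D^{\rm op}=\End_\Q(D)$, with the rank one idempotent $H_0=g_0\otimes g_0$ and the element $H=g\otimes g$. Let $\Psi$ be its four-linear form.

We need three bases of this algebra. The first is $\beta\otimes\beta$, which is positive. The second is the basis $\varepsilon$ of matrix units with respect to $\beta$. It is positive because $H_0(a)=\tr(g_0a)g_0$, so that $H_0$ has a positive matrix. The third is a positive basis $\gamma$ whose cone lies in the interiors of the cones of the first two. Let $\nu$ denote either of the first two bases. After scaling $\gamma$, we have
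\[
\gamma_k=\sum_iF_{ik}\nu_i,\qquad\nu^i=\sum_kF_{ik}\gamma^k,
\]
with positive integers $F_{ik}$ depending on $\nu$.

Now choose an invertible $g\in D$ close to $g_0$, and multiply it by a suitable positive integer. We may assume that $\tr(g^4)\neq0$, and that the following numbers are positive integers: the weights $W^\beta$ for $D$ and for $D^{\rm op}$, the matrix entries of $H$, and the numbers $\Psi(\nu_i,\nu_j,\gamma^k,\gamma^l)$ for both bases $\nu$.

Consider the following subshift. Each edge has an index $i$ of $\nu$ at its west or south end, an index $k$ of $\gamma$ at its other end, and one of $F_{ik}$ choices. Each vertex has one of $\Psi(\nu_i,\nu_j,\gamma^k,\gamma^l)$ choices. If we include the choice on each edge, together with its index $i$, in the data of its west or south vertex, we obtain $X(W^\gamma)$. If we include it, together with the index $k$, in the data of the other vertex, we obtain $X(W^\nu)$. Therefore
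\[
X(W^{\beta\otimes\beta})\cong X(W^\gamma)\cong X(W^\varepsilon).
\]

The first of these subshifts is the product of the subshifts $X(W^\beta)$ for $D$ and for $D^{\rm op}$. In the last, an edge carries two indices, one for each adjacent face. The weight of a vertex is a product of four entries of $H$, one for each corner, and each entry involves only indices belonging to the face at that corner. So the faces are independent of each other, and $X(W^\varepsilon)$ is a full shift.
\end{proof}

\subsubsection{Computation of the Brauer class}

\begin{prop}\label{value}
For $X=X(W^\beta)$ as in Proposition \ref{construction}, the algebra $\cA(X)$ has a wall, and $\delta[\cA(X)]=[D]$.
\end{prop}

\begin{proof}
As projections we take the conditions that an edge between the columns $x=0$ and $x=1$ has the index $1$. Let $\cL$ and $\cR$ be the algebras of local moves which involve only the variables on one side of these edges, and may read the indices on the edges without changing them. A move which preserves these indices is a product of a move on the left and a move on the right. So we have a wall.

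The map $\pi$ of Lemma \ref{wall to splitting} sends our projections to $1$. Hence $\cN_-$ is a quotient of the algebra $\cL_0$ of local moves on the half-plane $x\leq0$ with boundary index $1$. All weights are positive, so $\cL_0$ is simple, and $\cN_-=\cL_0$.

The algebra $\cL_0$ is the union of the algebras $\cL_0(R)$ of the rectangles of vertices $R=[-n,0]\times[a,b)$. The algebra $\cL_0(R)$ has one matrix summand for each assignment $w$ of indices to the edges leaving $R$ through its top, left and bottom sides. So $K(\cL_0(R))$ is the space of $\Q$-valued functions of $w$. The map induced by enlarging $R$ is contraction with the weights of the new vertices.

These contractions are computed from the identities
\begin{equation}\label{gluing}
\sum_i\tr(u\beta_i)\tr(\beta^iv)=\tr(uv),\qquad\sum_i\beta_iu\beta^i=\tr(u).
\end{equation}
The first joins two traces along an edge. The second closes a face, and produces the factor $\vartheta=\tr(g^4)$. So the contraction of the weights over any simply connected region is a power of $\vartheta$ times a single trace, read counterclockwise along its boundary.

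Let $\bar w\in D$ be the product of the basis or dual basis elements given by $w$, in counterclockwise order, with $g$ inserted at the corners of $R$ and $g^2$ between the other consecutive edges. For $u\in D$ define $[u]_R\in K(\cL_0(R))$ by
\[
[u]_R(w)=\vartheta^{\,n(b-a-1)}\tr(u\bar w).
\]
The elements $\bar w$ span $D$, so the map $u\mapsto[u]_R$ is injective. Put $\zeta=g\beta_1g$, an invertible element. From \eqref{gluing} we obtain the following.

\smallskip
(1) The class of the unit is $[\zeta^{b-a}]_R$.

(2) If $R'\supset R$ has the rows $[a',b')$, then $[u]_R$ maps to $[\zeta^{a-a'}u\,\zeta^{b'-b}]_{R'}$.

(3) If $R'$ has the same width as $R$ and lies directly above it, then the product of $[u]_R$ and $[v]_{R'}$ is $[uv]_{R\cup R'}$.

(4) If $R'$ is larger than $R$ on the top, left and bottom sides, then every element of $K(\cL_0(R))$ maps to some $[u]_{R'}$.
\smallskip

For (4), observe that $R'\setminus R$ is simply connected. Its contraction is a single trace, in which the free edges of $R'$ form one uninterrupted word. Contracting the remaining letters with any function of $w$ gives an element $u\in D$.

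By (2) and (4), the rule $[u]_R\mapsto\zeta^au\,\zeta^{-b}$ defines an isomorphism $K(\cL_0)\cong D$. By (1) and (3), it preserves the unit and the product given by placing projections one above the other. Thus $D_-\cong D$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

By Lemmas \ref{direct} and \ref{no anyons}, every class in $G_3^{\rm cl}$ contains an algebra with a periodic topological Hamiltonian and trivial anyon theory. This is the first statement of (ii). By Theorem \ref{condensation} it implies that $G_3^{\rm cl}\subset G_3^{\rm w}$.

The homomorphism $\delta:G_3^{\rm w}\to\Br^+(\Q)$ is injective by Theorem \ref{injective}. Its restriction to $G_3^{\rm cl}$ is surjective by Lemma \ref{direct} and Propositions \ref{construction} and \ref{value}. Therefore $G_3^{\rm cl}=G_3^{\rm w}$, and (iii) holds.

Let $A$ and $B$ be as in (i). Then $A\otimes B^\rho$ carries a periodic topological Hamiltonian whose anyon theory is a Drinfeld center. By Lemma \ref{basic}(iii) and Theorem \ref{condensation},
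\[
[A]-[B]=[A\otimes B^\rho]\in G_3^{\rm w}=G_3^{\rm cl}.
\]
This proves (i). Finally, tensoring with an algebra $\cA(X)$ and the Hamiltonian of Lemma \ref{no anyons} does not change the anyon theory. Together with (i), this gives the second statement of (ii). \qed

\end{document}
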